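# Spaces of nonnegatively curved metrics on toric manifolds over a cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every even dimension $2d\ge 4$ we exhibit a closed simply connected manifold, and a union of components of its space of nonnegatively curved metrics, on which the metric determines a smooth $d$-torus action up to finitely many choices. No symmetry of the metric is assumed. It follows that the higher homotopy groups of the diffeomorphism group inject into those of the space of nonnegatively curved metrics, and that bundles with fibrewise metrics in these components have compact structure group after a finite cover. Every metric in these components has a flat of dimension $d$ through every point. The manifolds are specified by labelled cubes, and the hypothesis is an arithmetic condition on the labels.

## 1. Introduction

The problem of understanding the space $\mathcal R(M)$ of metrics with $\sec\ge0$ on a closed manifold $M$, with its $C^\infty$ topology, has two sides. On the topological side, one asks how much of $\operatorname{Diff}(M)$ survives under the orbit map $\Phi\mapsto\Phi_*g$, and which smooth $M$-bundles carry fibrewise metrics with $\sec\geq 0$. On the geometric side, one asks whether zero curvature planes can be removed by deforming within $\mathcal R(M)$. Several kinds of results are known.

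- Farrell, Gang, Knopf and Ontaneda [FGKO] use Ricci flow to prove that sphere bundles with quarter-pinched fibres are linear.
- Hitchin's method [Hi] gives nontrivial classes in $\pi_k\mathcal R(M)$, see [CSS, KKR, FR]. The Kreck–Stolz invariant gives disconnected moduli spaces [KS, DKT]. These invariants factor through scalar curvature, for which the action of $\operatorname{Diff}(M)$ is controlled by cobordism [ERW].
- On open manifolds the metric determines a submanifold, the soul. Belegradek, Farrell and Kapovitch [BFK] use it to detect classes coming from pseudoisotopies.
- Berger [Be] and Bourguignon, Deschamps and Sentenac [BDS] obstruct first order, and certain analytic, deformations of products to positive curvature. Hsiang and Kleiner [HK] exclude positively curved metrics with symmetry on $S^2\times S^2$ and $\mathbb{CP}^2\#\mathbb{CP}^2$. On the other hand, Brendle and Hung [BH] recently constructed a positively curved metric on $S^2\times S^2$, and such metrics accumulate at the round product [BQ].

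Here we answer these questions for entire components of $\mathcal R(M)$, on a class of closed simply connected manifolds. The role of the soul is played by a family of flats filling $M$. We show that this family persists under every nonnegatively curved deformation, and that it determines a torus action.

The proof starts with Berger's integration of curvature along flats, and continues with an approximate form of O'Neill's formula [ON]. The errors are controlled by interpolation, as in Moser's method [Mo]. A penalized minimization in the manner of Ekeland [Ek] replaces the usual iteration. Our main result is the following.

**Theorem 1.1.** *For every $d\ge2$ there is a closed simply connected $2d$-manifold $M$, with an effective action of a $d$-torus $T$ and an invariant metric $g_0\in\mathcal R(M)$, such that $g_0$ lies in an open and closed, $\operatorname{Diff}(M)$-invariant subset $\mathcal F\subset\mathcal R(M)$ with these properties.*

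1. *The orbit map $\pi_k\operatorname{Diff}(M)\to\pi_k(\mathcal R(M),g_0)$ is split injective for $k\ge3$ and injective for $k=2$. For $k=1$ its kernel is the image of $\pi_1T$. Only finitely many mapping classes preserve the path component of $g_0$.*
2. *Suppose a smooth $M$-bundle over a connected manifold has a fibrewise metric with $\sec\ge0$, and one fibre is isometric to a member of $\mathcal F$. Then its structure group reduces to $T$ over a finite cover of the base. Conversely, every bundle with structure group $T$ has such a metric.*
3. *Every metric in $\mathcal F$ has a totally geodesic, immersed, flat $d$-torus through every point. In particular, $\mathcal F$ has a neighbourhood in the space of all metrics containing no metric which has $\sec\ge0$ everywhere and $\sec>0$ at some point.*

**Remark 1.2.** The theorem holds for the manifold of any labelled cube which is *rigid* in the sense of Definition 2.4. Examples are given in Section 7. For $d=2$ the manifold is $\mathbb{CP}^2\#\mathbb{CP}^2$, which was first given nonnegative curvature by Cheeger [Ch].

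**Remark 1.3.** Index theory detects a subgroup of rank at most one in each homotopy group. By contrast, part (1) implies that $\pi_1(\mathcal R(M),g_0)$ contains a free abelian group of rank $2^{d-1}-2d-1$ when $d\geq 5$ (Corollary 6.1).

**Remark 1.4.** We do not know whether $\mathcal F=\mathcal R(M)$. So we do not prove that $M$ has no positively curved metric, and part (2) says nothing about other components. Odd dimensions are not treated.

Section 2 introduces labelled cubes and the metrics adapted to them. Section 3 sets up a calculus of approximate flats. In Section 4 we construct exact flats for every nonnegatively curved metric near an adapted one. Section 5 proves compactness and local uniqueness. Theorem 1.1 is deduced in Section 6, and Section 7 contains the examples.

## 2. Adapted metrics on toric manifolds over a cube

### 2.1. Labelled cubes

Let $Q=[0,1]^d$ and $T=\mathbb R^d/2\pi\mathbb Z^d$. The opposite facets $F_i^0=\{x_i=0\}$ and $F_i^1=\{x_i=1\}$ have *direction* $i$. Facets of different directions are *adjacent*.

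**Definition 2.1.** A *labelled cube* assigns to each facet $F$ a vector $v_F\in\mathbb Z^d$, so that the labels at each vertex form a $\mathbb Z$-basis. We normalize $v_{F_j^0}=e_j$.

Index the complex coordinates of $(S^3)^d\subset(\mathbb C^2)^d$ by the facets. The labels define a homomorphism $T^{2d}\to T$. Its kernel $K$ is a torus acting freely on $(S^3)^d$. The quotient
$$M=(S^3)^d/K$$
is a closed simply connected $T$-manifold, toric in the sense of Davis and Januszkiewicz [DJ]. The product of round metrics descends to a $T$-invariant metric $g_0$ with $\sec\ge0$.

Define $q:Q\times T\to M$ by
$$q(x,\theta)=\theta\cdot\Big[\big(\sin\tfrac{\pi x_i}{2},\cos\tfrac{\pi x_i}{2}\big)_{i=1}^d\Big].$$
This map is onto. Over $x$ it collapses exactly the subtorus generated by the $v_F$ with $x\in F$.

Let $\nu$ be a vertex, with facets $F_1,\dots,F_d$. Put $y_j=|x_j-\nu_j|$ and write $\theta=\sum\phi_jv_{F_j}$. Then $w_j=y_je^{\mathrm i\phi_j}$ is a smooth chart on $M$, whose image is the open unit polydisc. These *vertex charts* cover $M$. We put $Q_\nu=\{y_j\le 2/3\text{ for all }j\}$, and fix a partition of unity $\rho_\nu$ on $Q$ with $\operatorname{supp}\rho_\nu\subset Q_\nu$.

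A scalar or vector valued function $u$ on $F\times T$ has *weight zero* if $\partial_{v_F}u=0$. It has *weight one* if $\partial_{v_F}^2u+u=0$. The corresponding Fourier projections are denoted $P_F^0$ and $P_F^1$.

### 2.2. Adapted metrics

For a map $f:Q\times T\to(M,g)$, write $f_i=\partial f/\partial x_i$. For $\alpha\in\mathbb R^d$, write $f_\alpha$ for the derivative in $\theta$ along $\alpha$. Put
$$\gamma_{ij}=\langle f_i,f_j\rangle,\qquad \xi_{i\alpha}=\langle f_i,f_\alpha\rangle .$$
Koszul's formula gives
$$\begin{aligned}2\langle\nabla_if_j,f_l\rangle&=\partial_i\gamma_{jl}+\partial_j\gamma_{il}-\partial_l\gamma_{ij},\\ 2\langle\nabla_if_j,f_\alpha\rangle&=\partial_i\xi_{j\alpha}+\partial_j\xi_{i\alpha}-\partial_\alpha\gamma_{ij}.\end{aligned}\tag{2.1}$$

**Definition 2.2.** A metric on $M$ is *adapted* if, for $f=q$, we have $\xi=0$ and $\gamma_{ij}=a_i^2\delta_{ij}$ for some constants $a_i>0$. The set of adapted metrics with $\sec\ge0$ is denoted $\mathcal A$.

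The metric $g_0$ is adapted, and $T$ preserves $\mathcal A$. An adapted metric is not required to be $T$-invariant.

**Lemma 2.3.** *An adapted metric has a totally geodesic, immersed, flat $d$-torus through every point. Each vertex chart is a normal coordinate system, and the metric at its centre is $\sum a_j^2|dw_j|^2$.*

*Proof.* By (2.1), $\nabla_iq_j=0$ over the interior of $Q$, hence everywhere. So rays from a vertex map to geodesics. The formula at the centre follows from the values of $\gamma$ at the vertex.

The formula for $q$ makes sense for $x\in\mathbb R^d$ and is $4\mathbb Z^d$-periodic. Reflecting $x$ in a facet $F$ has the same effect as adding $\pi v_F$ to $\theta$. Hence each $q(\cdot,\theta):\mathbb R^d/4\mathbb Z^d\to M$ is a flat, totally geodesic immersion. ∎

### 2.3. Rigid cubes

Characters of $T$ are linear forms $k:\mathbb Z^d\to\mathbb Z$.

**Definition 2.4.** A labelled cube is *rigid* if both of the following hold.

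- **(R1)** For each $i$, the labels of the facets of directions other than $i$ span $\mathbb R^d$.
- **(R2)** There is no character $k$ and pair $i\ne j$ such that $|k(v_F)|=1$ on both facets of direction $j$, $k(v_F)\neq0$ on both facets of direction $i$, and $k(v_F)=0$ on all other facets.

**Lemma 2.5.** *Assume (R1) and let $k\ne0$. The facets with $k(v_F)\ne0$ include two opposite facets and a facet of another direction.*

*Proof.* If they included no opposite pair, $k$ would vanish on the basis at some vertex. The last assertion is (R1). ∎

In Sections 3 to 6 the cube is assumed rigid.

## 3. Approximate flats

Fix a sequence of metrics converging smoothly to an adapted metric, and a sequence of numbers $\epsilon\ge0$ tending to $0$. We suppress the index of the sequence. All statements refer to its sufficiently late terms. Inner products and covariant derivatives are those of the metrics in the sequence.

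Embed $M$ in $\mathbb R^N$, with nearest point retraction $\operatorname{pr}$. Maps to $M$, and vector fields along them, are then $\mathbb R^N$-valued functions.

A sequence of functions on $Q\times T$, on $Q_\nu\times T$, or on a face of these, is *bounded* if it is bounded in every $C^\ell$ norm. It *lies in $\mathcal O(r)$* if
$$\|u\|_{C^\ell}\le C_{\ell,r'}\,\epsilon^{r'}\qquad\text{for all }\ell\text{ and all }0<r'<r .$$
We use the following facts freely.

- $\mathcal O(r)$ is preserved by differentiation, restriction, integration and multiplication by bounded sequences. Also $\mathcal O(r)\mathcal O(r')\subset\mathcal O(r+r')$.
- If $u\in\mathcal O(r)$ vanishes on $\{y_j=0\}$, then $u/y_j\in\mathcal O(r)$.
- By interpolation, a bounded sequence whose $L^1$, $L^2$ or supremum norm lies in $\mathcal O(r)$ is itself in $\mathcal O(r)$.
- By the Poincaré homotopy formula in $x$, a $1$-form in $\mathcal O(1)$ which is closed modulo $\mathcal O(r)$ equals $du+\mathcal O(r)$ for some $u\in\mathcal O(1)$.

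**Definition 3.1.** A *family* is a sequence of maps $f:Q\times T\to M$ converging smoothly to $q$.

- It is *incident* if $f$ has weight zero on every $F\times T$.
- It is *round* if it is incident and $f_i$ has weight one on $F\times T$ whenever $F$ has direction $i$.
- It has *order $r$* if there are constants $a_i$, converging to those of the limit metric, such that the *defects*
$$\gamma_{ij}-a_i^2\delta_{ij},\qquad \xi_{i\alpha},\qquad f_{v_F}|_{F\times T}\tag{3.1}$$
lie in $\mathcal O(r)$.

**Lemma 3.2.** *If $f_{v_F}\in\mathcal O(r)$ on every $F\times T$, then $f$ can be made incident by a change in $\mathcal O(r)$. If moreover $(\partial_{v_F}^2+1)f_i\in\mathcal O(r)$ on every facet of direction $i$, for all $i$, then $f$ can be made round by such a change.*

*Proof.* Let $y$ be the distance to $F$. Let $\kappa$ be a cut-off supported in $[0,1/2)$ and equal to $1$ near $0$. Put
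$$L_Fu=\kappa(y)\Big[(1-P_F^0)\,u|_F+y\,(1-P_F^1)\,\partial_yu|_F\Big].$$
The $L_F$ are projections. For adjacent facets they commute, and for opposite facets their products vanish. Thus $\tilde f=\prod_F(1-L_F)f$ is killed by every $L_F$. Since $L_Ff\in\mathcal O(r)$, we have $\tilde f=f+\mathcal O(r)$. Composition with $\operatorname{pr}$ preserves the weight conditions. For incidence alone, omit the second term of $L_F$. ∎

The same operators make a scalar function have weight zero on any chosen set of facets, also over $Q_\nu$.

Let $f$ be incident. Over $Q_\nu$ the fields $n_j=f_{\phi_j}/y_j$ are smooth. The vectors $f_1,\dots,f_d,n_1,\dots,n_d$ form a frame with bounded inverse, since this holds for $q$. Dividing by $y_j$ gives the next lemma.

**Lemma 3.3.** *Let $V$ be a vector field along an incident family. If all $\langle V,f_i\rangle$ and $\langle V,f_\alpha\rangle$ lie in $\mathcal O(r)$, then $V\in\mathcal O(r)$.*

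On $F\times T$ an incident family is constant along $v=v_F$. There $\nabla_v=\partial_v$, and this operator commutes with $\nabla_j$ for $j$ tangent to $F$, because $R(f_j,f_v)=0$.

**Lemma 3.4.** *Let $f$ be incident of order $r$. Then $\nabla_if_j\in\mathcal O(r)$. On a facet $F$ of direction $i$, with label $v$, we have*
$$|\partial_vf_i|=a_i+\mathcal O(r),\qquad \partial_v^2f_i+f_i\in\mathcal O(r).$$

*Proof.* The first assertion follows from (2.1) and Lemma 3.3. Hence $\partial_vf_i$ and $\partial_v^2f_i+f_i$ are parallel along $F$ modulo $\mathcal O(r)$. It suffices to prove the other assertions at a vertex.

In particular, $|\partial_vf_i|$ is independent of $x\in F$ modulo $\mathcal O(r)$. If $F'$ is adjacent to $F$, then $f_i$ is invariant under $v_{F'}$ on $F\cap F'$, and so is $|\partial_vf_i|$. By (R1), $|\partial_vf_i|$ is constant modulo $\mathcal O(r)$.

At a vertex $\nu$ of $F$, each $U_l=f_l(\nu,\cdot)$ depends only on $\phi_l$ and takes values in one fixed tangent space. Modulo $\mathcal O(r)$, the curve $U_i$ is orthogonal to the $2d-2$ uniformly independent vectors $U_l(0),U_l(\pi/2)$ with $l\ne i$. So, modulo $\mathcal O(r)$, it lies on a plane circle of radius $a_i$ and has constant speed. It winds once, because $f\to q$. Both assertions follow. ∎

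Thus every family of order $r$ can be made round by a change in $\mathcal O(r)$.

## 4. The construction of the flats

This section shows that adaptedness is stable among nonnegatively curved metrics.

**Theorem 4.1.** *Let a sequence $g_s\in\mathcal R(M)$ converge to an adapted metric. Then there are diffeomorphisms $\Phi_s\to\mathrm{id}$ such that $\Phi_s^*g_s$ is adapted for all large $s$.*

The proof rests on the following improvement of order.

**Proposition 4.2.** *Suppose the metrics of the sequence have $\sec\ge0$. Then a family of order $1$ can be changed into one of order $3/2$, by changing $f$ and the $a_i$ by terms in $\mathcal O(1)$.*

There are three things to do:

- improve the metric induced on the cubes $f(\cdot,\theta)$;
- show that the planes orthogonal to the tori $f(x,\cdot)$ are almost integrable;
- integrate these planes without losing incidence.

### 4.1. The induced metric

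**Lemma 4.3.** *After a change in $\mathcal O(1)$, we may assume that $f$ is incident of order $1$ and that $\gamma_{ij}=a_i^2\delta_{ij}+\mathcal O(2)$.*

*Proof.* Make $f$ round, and put $h_{ij}=\gamma_{ij}-a_i^2\delta_{ij}$. Let $F$ have direction $i$ and let $j,l\neq i$. Since $\partial_i\gamma_{jl}=\langle\nabla_jf_i,f_l\rangle+\langle f_j,\nabla_lf_i\rangle$, on $F\times T$ we have:
$$h_{jl}\text{ has weight zero},\qquad h_{ij}\text{ and }\partial_ih_{jl}\text{ have weight one}.\tag{4.1}$$

*Curvature along the cubes.* For $i\ne j$,
$$\langle R(f_i,f_j)f_j,f_i\rangle=\partial_i\partial_jh_{ij}-\tfrac12\partial_i^2h_{jj}-\tfrac12\partial_j^2h_{ii}+|\nabla_if_j|^2-\langle\nabla_if_i,\nabla_jf_j\rangle .$$
The last two terms lie in $\mathcal O(2)$. The first three integrate to zero over $Q\times T$, because by (4.1) their boundary terms have mean zero in $\theta$. The left side is nonnegative and bounded, so it lies in $\mathcal O(2)$.

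The norm of an algebraic curvature tensor with $\sec\ge0$ is bounded by a multiple of its scalar curvature. Hence all $\langle R(f_i,f_j)f_l,f_m\rangle$ lie in $\mathcal O(2)$. Polarizing the identity above, the linearized curvature of $h$ lies in $\mathcal O(2)$. Equivalently, the forms $\sum_m(\partial_lh_{jm}-\partial_jh_{lm})\,dx_m$ are closed modulo $\mathcal O(2)$.

Integrating twice, as in Saint-Venant's theorem, gives $Y_1,\dots,Y_d\in\mathcal O(1)$ with
$$h_{jl}=\partial_jY_l+\partial_lY_j+\mathcal O(2).\tag{4.2}$$
We may add to $Y$ any infinitesimal Euclidean motion in $\mathcal O(1)$ depending on $\theta$. We may also subtract $b_jx_j$ from $Y_j$, with $b_j\in\mathcal O(1)$ constant, if we replace $a_j^2$ by $a_j^2+2b_j$.

*Boundary values of $Y$.* We claim that these operations achieve, modulo $\mathcal O(2)$:
$$Y_j\text{ has weight one on the facets of direction }j,\text{ and weight zero on the others.}\tag{4.3}$$

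Sort the characters $k$ into finitely many types, according to the values $\min(|k(v_F)|,2)$. The projection onto a type is a polynomial in the $P_F^0$ and $P_F^1$, so it preserves $\mathcal O(r)$. We treat one type at a time and compute modulo $\mathcal O(2)$. "Constant" will mean independent of $x$.

For a set $J$ of directions, let $S_J$ consist of

- the facets with direction outside $J$ and $k(v_F)\ne0$, and
- the facets with direction in $J$ and $|k(v_F)|\neq1$.

Then (4.3) says that $Y_j=0$ on the facets in $S_{\{j\}}$. Note that a union of facets is connected unless it is exactly one opposite pair.

Put $\Omega_{jl}=\partial_lY_j-\partial_jY_l$, so that $\partial_m\Omega_{jl}=\partial_lh_{jm}-\partial_jh_{lm}$. By (4.1), on each facet in $S_{\{j,l\}}$ we have $h_{jl}=0$, and $\Omega_{jl}$ is constant.

These constants agree. This is clear unless $S_{\{j,l\}}=\{F_i^0,F_i^1\}$. In that case let $\Delta_m$ denote the difference of the values at $x_m=1$ and $x_m=0$. On $F_i^0$ and $F_i^1$ we have $\Omega_{jl}=2\Delta_lY_j$, so we must show $\Delta_i\Delta_lY_j=0$. Up to exchanging $j$ and $l$, there are two cases.

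- Suppose $i=j$. Both facets of direction $l$ have $|k(v_F)|=1$, so $\partial_jY_j=0$ on them. Hence $\Delta_j\Delta_lY_j=0$.
- Suppose $i\notin\{j,l\}$. All six facets of directions $i,j,l$ have $k(v_F)\ne0$, so the tangential part of $Y$ on each is a Killing field. Restrict to a $3$-dimensional face in these directions, and put
$$c_i=\Delta_j\Delta_lY_i,\qquad c_j=\Delta_i\Delta_lY_j,\qquad c_l=\Delta_i\Delta_jY_l,$$
computed from the values at the vertices. The Killing equations give $c_j+c_l=c_i+c_l=c_i+c_j=0$. So $c_j=0$.

After subtracting a rotation, $\Omega_{jl}=0$ on $S_{\{j,l\}}$ for all $j\ne l$. Hence $\partial_lY_j=0$ there.

Now let $F\in S_{\{j\}}$. If $l\ne j$ is tangent to $F$, then $F\in S_{\{j,l\}}$, so $\partial_lY_j=0$ on $F$. If $j$ is tangent to $F$, then $2\partial_jY_j=h_{jj}=0$ on $F$. So $Y_j$ is constant on $F$. A translation removes these constants, unless $S_{\{j\}}=\{F_i^0,F_i^1\}$.

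The case $i\neq j$ is excluded by (R2). If $i=j$, then (R1) gives $k=0$, and we subtract an affine function of $x_j$. This proves (4.3).

*Moving the family.* Define a vector field along $f$ by
$$V=\sum_\nu\rho_\nu\sum_ja_j^{-2}\big(Y_j\,f_j+\partial_{\phi_j}Y_j\;\nabla_{\phi_j}f_j\big),$$
where the $\phi_j$ are the angles at $\nu$. We have
$$\langle\nabla_\alpha f_j,f_l\rangle=\partial_j\xi_{l\alpha}-\langle f_\alpha,\nabla_jf_l\rangle\in\mathcal O(1).$$
Therefore $\langle V,f_l\rangle=Y_l+\mathcal O(2)$.

On a facet $F$ of direction $i$, only vertices of $F$ contribute to $V$. By (4.3), the terms with $j\ne i$ have weight zero modulo $\mathcal O(2)$. Writing a prime for $\partial_{v_F}$, the remaining term satisfies
$$(Y_if_i+Y_i'f_i')'=(Y_i+Y_i'')f_i'+Y_i'(f_i+f_i'')\in\mathcal O(2).$$
So $\operatorname{pr}(f-V)$ has incidence defect in $\mathcal O(2)$. Its induced metric is
$$\gamma_{jl}-\langle\nabla_jV,f_l\rangle-\langle f_j,\nabla_lV\rangle+\mathcal O(2)=\gamma_{jl}-\partial_jY_l-\partial_lY_j+\mathcal O(2).$$
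Now apply (4.2) and Lemma 3.2. ∎

### 4.2. The orthogonal planes

Let $f$ be as in Lemma 4.3. A vector field on $Q\times T$ is *vertical* if it is tangent to $T$. For vector fields $X,Z$ on $Q\times T$ we abbreviate
$$\langle X,Z\rangle=\langle df(X),df(Z)\rangle,\qquad \nabla_XZ=\nabla_X(df(Z)).$$

**Lemma 4.4.** *There are vertical fields $A_j\in\mathcal O(1)$ such that the fields $X_j=\partial_j-A_j$ have these properties.*

1. *$\langle X_j,f_\alpha\rangle\in\mathcal O(2)$ for all $\alpha$.*
2. *On a facet $F$ whose direction is not $j$, the field $\partial_{v_F}A_j$ is a multiple of $v_F$.*

*Proof.* Both conditions survive patching with the $\rho_\nu$, so we work over $Q_\nu$. Let $\sum_lc_j^ln_l$ be the orthogonal projection of $f_j$ to the span of the $n_l$. Thus
$$\sum_l\langle n_m,n_l\rangle\, c_j^l=\langle f_j,n_m\rangle .\tag{4.4}$$
The right side is $\xi_{j\phi_m}/y_m$, so $c_j^l\in\mathcal O(1)$.

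On $\{y_m=0\}$ we have $n_m=\pm\partial_{\phi_m}f_m$, while $f_l$ and $n_l$ are independent of $\phi_m$ for $l\ne m$. Hence, on this facet:

- $\langle f_j,n_m\rangle$ is a constant multiple of $\partial_{\phi_m}\gamma_{jm}$, so it lies in $\mathcal O(2)$;
- $\langle n_l,n_m\rangle=\pm\partial_{\phi_m}\langle n_l,f_m\rangle\in\mathcal O(1)$ for $l\ne m$.

By (4.4), $c_j^m\in\mathcal O(2)$ on $\{y_m=0\}$. Put
$$A_j=\sum_lA_j^l\,\partial_{\phi_l},\qquad A_j^l=\big(c_j^l-c_j^l|_{y_l=0}\big)/y_l .$$
Then $df(A_j)=\sum_l c_j^ln_l+\mathcal O(2)$, which gives (1).

Now let $m\ne j$. On $\{y_m=0\}$, the other equations in (4.4) determine the $c_j^l$ with $l\ne m$, modulo $\mathcal O(2)$, from data independent of $\phi_m$. So $\partial_{\phi_m}A_j^l\in\mathcal O(2)$ there. The operators of Lemma 3.2 make these derivatives vanish after a change in $\mathcal O(2)$. This gives (2). ∎

By (2), on a facet $F$ whose direction is not $j$, the fields $df(X_j)$ and $\nabla_{X_j}X_j$ have weight zero.

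**Lemma 4.5.** *The brackets $B_{ij}=[X_i,X_j]$ and the derivatives $\nabla_{X_i}X_j$ lie in $\mathcal O(3/2)$.*

*Proof.* The field $B_{ij}$ is vertical and lies in $\mathcal O(1)$. Also $\langle X_i,X_j\rangle=a_i^2\delta_{ij}+\mathcal O(2)$. The bracket of $X_i$ with a vertical field is vertical. So Koszul's formula, Lemma 4.4(1) and Lemma 3.3 give
$$\nabla_{X_i}X_j=\tfrac12\,df(B_{ij})+\mathcal O(2).\tag{4.5}$$

Fix $i\ne j$, and write $X=X_i$, $Z=X_j$, $B=B_{ij}$. Then
$$\begin{aligned}\langle R(X,Z)Z,X\rangle={}&X\langle\nabla_ZZ,X\rangle-Z\langle\nabla_XZ,X\rangle-\langle\nabla_ZZ,\nabla_XX\rangle\\&+\langle\nabla_XZ,\nabla_ZX\rangle-\langle\nabla_BZ,X\rangle .\end{aligned}$$
By (4.5), the third term lies in $\mathcal O(3)$ and the fourth is $-\frac14|B|^2+\mathcal O(3)$. Moreover
$$\langle\nabla_BZ,X\rangle=Z\langle B,X\rangle-\langle B,\nabla_ZX\rangle+\langle[B,Z],X\rangle=\tfrac12|B|^2+\mathcal O(3).$$
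Since $\sec\geq0$, we obtain
$$\tfrac34|B|^2\le\partial_i\langle\nabla_ZZ,X\rangle+\partial_j\langle\nabla_XX,Z\rangle-\partial_i\partial_j\langle X,Z\rangle+\mathcal O(3).\tag{4.6}$$
We integrate over $Q\times T$ and show that the boundary terms lie in $\mathcal O(3)$.

*Facets.* Let $F$ have direction $i$ and label $v$. On $F\times T$, the field $\nabla_ZZ$ has weight zero and lies in $\mathcal O(2)$. The mean of $df(X)$ along $v$ lies in $\mathcal O(1)$, by Lemma 3.4. So the mean of $\langle\nabla_ZZ,X\rangle$ lies in $\mathcal O(3)$. The second term of (4.6) is handled in the same way.

*Faces of codimension two.* Let $F'$ have direction $j$ and label $v'$. Over $F\cap F'$, the field $U=df(X)$ is $v'$-invariant and $W=df(Z)$ is $v$-invariant. Let $\bar U,\bar W\in\mathcal O(1)$ be their means along $v$ and $v'$ respectively. The mean of $\langle U,W\rangle$ along both circles is $\langle\bar U,\bar W\rangle$.

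Over $Q_\nu$, with $\nu\in F\cap F'$, consider the frame made of the three groups
$$\{U,\partial_vU\},\qquad\{W,\partial_{v'}W\},\qquad\{df(X_l),\,n_l:\ l\ne i,j\}.$$
The last group is invariant under both circles. Differentiating and averaging the relations $\langle X_a,X_b\rangle\in\mathcal O(2)$, for $a\neq b$, and $\langle X_a,n_l\rangle\in\mathcal O(2)$, we find that modulo $\mathcal O(2)$:

- the first group is orthogonal to the other two;
- $\bar W$ is orthogonal to the first group;
- $\bar U$ is orthogonal to the second and third groups.

Expand $\bar W$ in this frame. All coefficients lie in $\mathcal O(1)$, and those of the first group lie in $\mathcal O(2)$. Pairing with $\bar U$ gives $\langle\bar U,\bar W\rangle\in\mathcal O(3)$.

Therefore $\int|df(B)|^2\in\mathcal O(3)$, and $df(B)\in\mathcal O(3/2)$. Dividing by the $y_l$ gives $B\in\mathcal O(3/2)$. The remaining assertion follows from (4.5). ∎

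### 4.3. Integrating the planes

*Proof of Proposition 4.2.* We have $B_{ij}=\partial_jA_i-\partial_iA_j+\mathcal O(2)$. By Lemma 4.5 there is $\chi:Q\times T\to\mathbb R^d$ in $\mathcal O(1)$ with
$$\partial_j\chi=A_j+\mathcal O(3/2).$$
We may still add to $\chi$ a function of $\theta$ in $\mathcal O(1)$. For the family $f(x,\theta-\chi(x,\theta))$, the first two defects in (3.1) lie in $\mathcal O(3/2)$. So does the third, provided that
$$\partial_{v_F}\chi\in\mathbb R v_F+\mathcal O(3/2)\quad\text{on every }F\times T.\tag{4.7}$$

Let $F$ have direction $i$ and label $v$. On $F\times T$ put
$$m_F=\log\big(|\nabla_vX_i|/a_i\big).$$
By Lemma 3.4, $m_F\in\mathcal O(1)$. For $j\ne i$, Lemma 4.4(2) gives $[X_j,v]=\partial_vA_j=\lambda_jv$ for some function $\lambda_j$. Since $df(v)=0$,
$$\nabla_{X_j}\nabla_vX_i=\nabla_v\nabla_{X_j}X_i+\lambda_j\nabla_vX_i=\lambda_j\nabla_vX_i+\mathcal O(3/2).$$
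Thus $\partial_jm_F=\lambda_j+\mathcal O(3/2)$. It follows that
$$\partial_v\chi-m_Fv=\beta_F(\theta)+\mathcal O(3/2)\quad\text{on }F\times T,\tag{4.8}$$
for some $\beta_F\in\mathcal O(1)$ independent of $x$.

If $F'$ is adjacent to $F$, then $m_F$ is $v_{F'}$-invariant over $F\cap F'$, and $m_{F'}$ is $v_F$-invariant there. Differentiating (4.8) gives
$$\partial_{v_{F'}}\beta_F-\partial_{v_F}\beta_{F'}\in\mathcal O(3/2).\tag{4.9}$$

For each $k\ne0$ choose a facet $F$ with $k(v_F)\ne0$, making the same choice for $\pm k$. Set $\hat\beta(k)=\hat\beta_F(k)/(\mathrm i\,k(v_F))$. These are the Fourier coefficients of a function $\beta\in\mathcal O(1)$.

By Lemma 2.5, the facets with $k(v_F)\ne0$ are connected under adjacency, and every facet is adjacent to one of them. Applying (4.9) along chains of such facets involves only division by nonzero integers and a loss of one power of $|k|$. Hence, for every $F$, the function $\beta_F-\partial_{v_F}\beta$ is constant modulo $\mathcal O(3/2)$.

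Replace $\chi$ by $\chi-\beta$. Then $\beta_F$ in (4.8) may be taken constant. Averaging (4.8) over $T$ shows that this constant lies in $\mathbb Rv_F+\mathcal O(3/2)$. This is (4.7). ∎

### 4.4. From approximate to exact flats

*Proof of Theorem 4.1.* Consider the manifold of triples $\sigma=(p,u,a)$, where $p\in M$, $u:\mathbb C^d\to T_pM$ is a real linear isomorphism, and $a\in(0,\infty)^d$. Give it a complete Riemannian metric. Put
$$E_{s,\sigma}(x,\theta)=\exp^{g_s}_p\Big(u\big(x_1e^{\mathrm i\theta_1},\dots,x_de^{\mathrm i\theta_d}\big)\Big).$$
Let $\delta_s(\sigma)$ be the sum of the supremum norms of the defects (3.1) of this map, with $\alpha=e_1,\dots,e_d$.

By Lemma 2.3, for the limit metric $q$ has this form, for some triple $\sigma_\infty$. So $\delta_s(\sigma_\infty)\to0$. Choose $\sigma_s$ minimizing
$$\delta_s(\sigma)^{1/2}+\operatorname{dist}(\sigma,\sigma_\infty),$$
and put $\epsilon=\delta_s(\sigma_s)$. Then $\sigma_s\to\sigma_\infty$ and $\epsilon\to0$. By interpolation, $f=E_{s,\sigma_s}$ is a family of order $1$.

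Proposition 4.2 and Lemmas 3.2 and 3.4 give a round family $f'=f+\mathcal O(1)$ of order $3/2$, with constants $a'$. Being round, it satisfies
$$f'(0,\theta)=p',\qquad f'_j(0,\theta)=u'(e^{\mathrm i\theta_j}e_j)$$
for some point $p'$ and real linear map $u'$. The triple $\sigma_s'=(p',u',a')$ is within $\mathcal O(1)$ of $\sigma_s$.

Since $\nabla_if'_j\in\mathcal O(3/2)$, the curves $t\mapsto f'(tx,\theta)$ solve the geodesic equation up to $\mathcal O(3/2)$. Hence $f'=E_{s,\sigma_s'}+\mathcal O(3/2)$, and $\delta_s(\sigma_s')\in\mathcal O(3/2)$. Minimality of $\sigma_s$ now gives
$$\epsilon^{1/2}\le\delta_s(\sigma_s')^{1/2}+\operatorname{dist}(\sigma_s',\sigma_s)\le C\epsilon^{2/3}.$$
So $\epsilon=0$ for all large $s$.

For such $s$, all error terms in Lemma 3.4 vanish. Thus $f$ is round and $\nabla_if_j=0$. By incidence, $f=\Phi_s\circ q$ for a map $\Phi_s:M\to M$. In the chart at any vertex $\nu$ we have
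$$\Phi_s(w)=\exp^{g_s}_{p_\nu}(u_\nu w),$$
where the point $p_\nu$ and the linear map $u_\nu$ are read off from the $1$-jet of $f$ at $\nu$. Hence $\Phi_s$ is smooth and converges smoothly to the identity. It is therefore a diffeomorphism for large $s$, and $\Phi_s^*g_s$ is adapted. ∎

## 5. Compactness and local uniqueness

We now study the set of all diffeomorphisms which make a given metric adapted. Put
$$\widetilde{\mathcal F}=\operatorname{Diff}(M)\times_T\mathcal A,\qquad \Theta:\widetilde{\mathcal F}\to\mathcal R(M),\quad\Theta[\Phi,g]=\Phi_*g .$$

**Proposition 5.1.** *The map $\Theta$ is proper.*

*Proof.* Suppose $g_s\to g$ and $\Phi_s^*g_s$ is adapted, with constants $a_j$ depending on $s$. The sets $\{x_j=0\}$ and $\{x_j=1\}$ are at distance at least $a_j$, so $a_j\le\operatorname{diam}(g_s)$. Two adjacent vertices are joined by a circle of geodesics of length $a_j$, so $a_j\ge\operatorname{inj}(g_s)$. Thus the $a_j$ stay in a compact subset of $(0,\infty)$.

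By Lemma 2.3, in each vertex chart $\Phi_s(w)=\exp^{g_s}_{p_\nu}(u_\nu w)$, where $u_\nu$ is a linear isometry from $\sum a_j^2|dw_j|^2$. Along a subsequence, all these data converge. So $\Phi_s$ converges smoothly to a map $\Phi$ of the same form.

Fix $w$ in the open polydisc, and $\eta>0$ with $(1+\eta)w$ still in it. Since $\Phi_s$ is a diffeomorphism, the geodesic $t\mapsto\Phi_s(tw)$ has no conjugate points on $[0,1+\eta]$. Its index form is therefore nonnegative, and this passes to the limit. So the limit geodesic has no conjugate point at $t=1$.

Hence $\Phi$ is a local diffeomorphism. As $M$ is closed and simply connected, $\Phi$ is a diffeomorphism. Finally, $\Phi_s^*g_s\to\Phi^*g$, which is adapted. ∎

**Proposition 5.2.** *The map $\Theta$ is locally injective.*

*Proof.* Otherwise there are adapted metrics $g_s\to g$ and diffeomorphisms $\Phi_s\to\mathrm{id}$, not in $T$, with $\Phi_s^*g_s$ adapted.

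Let $\sigma_\infty$ be the frame of $M$ given by the chart at the vertex $0$, and let $\sigma_s$ be its image under $\Phi_s$. The maps $q$ and $\Phi_s\circ q$ are the $g_s$-exponential families of these two frames. Hence $\sigma_s$ is not in the $T$-orbit of $\sigma_\infty$.

Give the frame bundle a metric invariant under the right action of $T$. After composing $\Phi_s$ with elements of $T$, we may assume that $\sigma_\infty$ is the point of that orbit nearest to $\sigma_s$, at distance $t_s>0$. Along a subsequence,
$$t_s^{-1}(\Phi_s\circ q-q)\longrightarrow V$$
smoothly. Here $V$ is the variation of the exponential family along a unit vector $\dot\sigma$ orthogonal to the orbit. It has weight zero on every facet.

Put $Y_j=\langle V,q_j\rangle$. Then (4.3) holds exactly. Since both families induce constant diagonal metrics on the cubes,
$$\partial_jY_l+\partial_lY_j=2b_j\delta_{jl}$$
with constants $b_j$. So each $Y_j$ is affine in $x$. We show that each Fourier mode $k$ of $Y$ vanishes.

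- If $k=0$, then $Y_j$ vanishes on both facets of direction $j$, so $Y_j=0$.
- If $k\ne0$, the mode is a Killing field. By Lemma 2.5, $k(v_F)\ne0$ on both facets of some direction $i$. For $j\ne i$, the component $Y_j$ vanishes on both, so $Y_j=0$. Then $Y_i$ is independent of $x$. It vanishes on the further facet supplied by Lemma 2.5, so $Y_i=0$.

Thus $Y=0$. At the vertex $0$, the vector $V$ is orthogonal to all the vectors $U_j(\theta_j)=q_j(0,\theta)$, so it vanishes. There $\nabla_jV=\Lambda U_j(\theta_j)$ for an endomorphism $\Lambda$ of the tangent space. The equations $\partial_jY_l=0$ give
$$\langle\Lambda U_j(\theta_j),U_l(\theta_l)\rangle=0\quad\text{for all }j,l,\theta.$$
So $\Lambda$ preserves each coordinate plane and is skew on it. This says that $\dot\sigma$ is tangent to the $T$-orbit, a contradiction. ∎

By Theorem 4.1 and equivariance, $\Theta$ is an open map. With the two propositions, it is a proper local homeomorphism of metrizable spaces. We have proved the following.

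**Theorem 5.3.** *For a rigid cube, the image $\mathcal F$ of $\Theta$ is open and closed in $\mathcal R(M)$. The map $\Theta:\widetilde{\mathcal F}\to\mathcal F$ is a $\operatorname{Diff}(M)$-equivariant covering with finite fibres.*

A point $[\Phi,g]$ of the fibre determines the smooth torus action $\Phi T\Phi^{-1}$. This is the sense in which a metric in $\mathcal F$ determines a torus action.

## 6. Diffeomorphism groups and bundles

*Proof of Theorem 1.1.* Rigid cubes exist for every $d\ge2$, by Section 7.1. Take $M$, $g_0$ and $\mathcal F$ as above.

(1) The projection $\widetilde{\mathcal F}\to\operatorname{Diff}(M)/T$ has the section $[\Phi]\mapsto[\Phi,g_0]$, because $g_0$ is $T$-invariant. The orbit map is the composition
$$\operatorname{Diff}(M)\to\operatorname{Diff}(M)/T\to\widetilde{\mathcal F}\to\mathcal F .$$
The first map is a principal $T$-bundle, the second has a left inverse, and the third is a covering. This gives the assertions about $\pi_k$.

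Let $[\Psi_1,g_1],\dots,[\Psi_r,g_r]$ be the fibre over $g_0$. Suppose a path in $\mathcal R(M)$ joins $g_0$ to $\Phi_*g_0$. Its lift starting at $[\mathrm{id},g_0]$ ends at some $[\Phi\Psi_j,g_j]$. Since $T$ is connected, $\Phi$ is isotopic to $\Psi_j^{-1}$. So only finitely many mapping classes occur.

(2) The base $B$ is connected and $\mathcal F$ is open and closed, so every fibre is isometric to a member of $\mathcal F$. Thus the fibrewise metric is a section of the associated bundle with fibre $\mathcal F$. Its preimage in the associated bundle with fibre $\widetilde{\mathcal F}$ is a finite cover of $B$. Over this cover we get a section of the associated bundle with fibre $\operatorname{Diff}(M)/T$, that is, a reduction to $T$. Conversely, $g_0$ induces a fibrewise metric on any bundle with structure group $T$.

(3) The first assertion is Lemma 2.3. For the second, take the complement of the closed set $\mathcal R(M)\setminus\mathcal F$ in the space of all metrics. ∎

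Classical results on diffeomorphism groups now give a large fundamental group.

**Corollary 6.1.** *For a rigid cube with $d\ge5$, the group $\pi_1(\mathcal R(M),g_0)$ contains a free abelian group of rank $2^{d-1}-2d-1$.*

*Proof.* Let $\widetilde{\operatorname{Diff}}(M)$ be the block diffeomorphism group, and $G(M)$ the space of self homotopy equivalences. The group $\pi_2(G(M)/\widetilde{\operatorname{Diff}}(M))$ is the structure set of $M\times D^2$ relative to its boundary [BLR]. By the surgery exact sequence [Wa], its rank is at least
$$\sum_{j\geq1} b_{4j-2}(M)-1=2^{d-1}-1,$$
since $b_{2j}(M)=\binom dj$.

The minimal model of $M$ has $d$ generators of degree $2$ and $d$ of degree $3$. Its derivations of degree $-2$ form a space of dimension $d$. So $\pi_2G(M)$ has rank at most $d$ [Su]. Hence $\pi_1\widetilde{\operatorname{Diff}}(M)$ has rank at least $2^{d-1}-d-1$.

By Cerf's theorem [Ce], pseudoisotopies of a closed simply connected manifold of dimension at least five are isotopic to the identity. So $\pi_1\operatorname{Diff}(M)\to\pi_1\widetilde{\operatorname{Diff}}(M)$ is onto. By Theorem 1.1(1), the orbit map loses rank at most $d$. ∎

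## 7. Examples

### 7.1. A rigid cube in every dimension

Let $d\ge2$, with indices taken modulo $d$. Put $c_1=2$ and $c_j=1$ otherwise, and label
$$v_{F_j^0}=e_j,\qquad v_{F_j^1}=e_j-c_je_{j-1}.$$
The determinant of the labels is $1-\prod c_j=-1$ at the vertex $(1,\dots,1)$, and $1$ at every other vertex. So this is a labelled cube.

A character $k$ takes the values $(k_j,\ k_j-c_jk_{j-1})$ on the facets of direction $j$. Both vanish only if $k_j=k_{j-1}=0$. This gives (R1).

Suppose $k$ violates (R2), with directions $i$ and $j$. Then $k_i,k_j\ne0$, so $k$ is nonzero in the directions $i+1$ and $j+1$. This forces $d=2$. The values are then
$$(k_1,\ k_1-2k_2)\qquad\text{and}\qquad(k_2,\ k_2-k_1).$$
If both entries of the first pair are $\pm1$, then $k_2\in\{0,k_1\}$. If both entries of the second are $\pm1$, then $k_1\in\{0,2k_2\}$. In either case the other pair contains a zero, a contradiction. So the cube is rigid.

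Call the resulting manifold $M_d$. The manifold $M_2$ is $\mathbb{CP}^2\#\mathbb{CP}^2$, in Totaro's description as a torus quotient of $S^3\times S^3$ [To].

### 7.2. Sphere bundles and products

Let $d\ge3$ and choose nonzero integers $t_1,\dots,t_d$. In the previous example, add $t_je_{d+1}$ to $v_{F_j^1}$, and label both facets of a new direction $d+1$ by $e_{d+1}$. The resulting manifold is an $S^2$-bundle over $M_d$.

This cube is rigid. Characters with $k_{d+1}=0$ are covered by Section 7.1. Suppose $k_{d+1}\ne0$ and $k$ vanishes in all the old directions except possibly $i$. Choose $l\notin\{i,i+1\}$. Then $k_l=k_{l-1}=0$, so $k(v_{F_l^1})=t_lk_{d+1}\ne0$, a contradiction.

A product of rigid cubes is also rigid. Indeed, a character violating (R2) with its two directions in different factors would violate (R1) in each factor.

### 7.3. A cube which is not rigid

The labels $v_{F_j^0}=v_{F_j^1}=e_j$, with $d=2$, give $S^2\times S^2$ with a product of round metrics. Here (R1) fails. So does the conclusion of Theorem 4.1, since this metric is a smooth limit of positively curved metrics [BQ, Theorem II.1.1].

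## References

[Be] M. Berger, *Trois remarques sur les variétés riemanniennes à courbure positive*, C. R. Acad. Sci. Paris 263 (1966).

[BDS] J.-P. Bourguignon, A. Deschamps, P. Sentenac, *Conjecture de H. Hopf sur les produits de variétés*, Ann. Sci. École Norm. Sup. 5 (1972).

[BFK] I. Belegradek, F. T. Farrell, V. Kapovitch, *Space of nonnegatively curved metrics and pseudoisotopies*, J. Differential Geom. 105 (2017).

[BH] S. Brendle, P. K. Hung, *A metric on $S^2\times S^2$ with positive sectional curvature*, arXiv:2608.19068.

[BLR] D. Burghelea, R. Lashof, M. Rothenberg, *Groups of automorphisms of manifolds*, Lecture Notes in Math. 473, Springer, 1975.

[BQ] D. Burago, H. Qiu, *Rigidity and positive curvature near product metrics on $S^2\times S^2$*, arXiv:2612.00394.

[Ce] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970).

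[Ch] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Differential Geom. 8 (1973).

[CSS] D. Crowley, T. Schick, W. Steimle, *The Gromoll filtration, Toda brackets and positive scalar curvature*, J. Topol. 11 (2018).

[DJ] M. Davis, T. Januszkiewicz, *Convex polytopes, Coxeter orbifolds and torus actions*, Duke Math. J. 62 (1991).

[DKT] A. Dessai, S. Klaus, W. Tuschmann, *Nonconnected moduli spaces of nonnegative sectional curvature metrics on simply connected manifolds*, Bull. Lond. Math. Soc. 50 (2018).

[Ek] I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974).

[ERW] J. Ebert, O. Randal-Williams, *The positive scalar curvature cobordism category*, Duke Math. J. 171 (2022).

[FGKO] F. T. Farrell, Z. Gang, D. Knopf, P. Ontaneda, *Sphere bundles with 1/4-pinched fiberwise metrics*, Trans. Amer. Math. Soc. 369 (2017).

[FR] G. Frenck, J. Reinhold, *Bundles with non-multiplicative Â-genus and spaces of metrics with lower curvature bounds*, Int. Math. Res. Not. (2022).

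[Hi] N. Hitchin, *Harmonic spinors*, Adv. Math. 14 (1974).

[HK] W.-Y. Hsiang, B. Kleiner, *On the topology of positively curved 4-manifolds with symmetry*, J. Differential Geom. 29 (1989).

[KKR] M. Krannich, A. Kupers, O. Randal-Williams, *An $\mathbb{HP}^2$-bundle over $S^4$ with nontrivial Â-genus*, C. R. Math. 359 (2021).

[KS] M. Kreck, S. Stolz, *Nonconnected moduli spaces of positive sectional curvature metrics*, J. Amer. Math. Soc. 6 (1993).

[Mo] J. Moser, *A rapidly convergent iteration method and non-linear partial differential equations I*, Ann. Scuola Norm. Sup. Pisa 20 (1966).

[ON] B. O'Neill, *The fundamental equations of a submersion*, Michigan Math. J. 13 (1966).

[Su] D. Sullivan, *Infinitesimal computations in topology*, Publ. Math. IHÉS 47 (1977).

[To] B. Totaro, *Cheeger manifolds and the classification of biquotients*, J. Differential Geom. 61 (2002).

[Wa] C. T. C. Wall, *Surgery on compact manifolds*, 2nd ed., Amer. Math. Soc., 1999.
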